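\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cb}{Cb}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CF}{\mathcal F}
\newcommand{\FF}{\mathbb F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\aclM}{\acl_{\CM}}
\newcommand{\eps}{\epsilon}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\begin{document}

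\title{Zilber's Trichotomy for All Relics of T-convex Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Castle and Hasson showed that a non-locally modular strongly minimal structure defined on a real sort of a $T$-convex field is two-dimensional. We prove the full Zilber trichotomy for these fields, in all imaginary sorts and with no assumption on the growth of $T$. Every non-locally modular strongly minimal relic interprets the algebraic closure of the residue field of a definable convex subring, and induces no further structure on it. The same holds for relics of any expansion of a dense o-minimal structure by externally definable sets. The imaginary sorts are controlled by an estimate for planar webs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \textit{relic} of a structure $\CN$ is a structure whose universe and definable sets are interpretable in $\CN$. The \textit{Zilber trichotomy} for $\CN$-relics asserts that every strongly minimal relic is locally modular or interprets an algebraically closed field. Peterzil conjectured it for o-minimal $\CN$. Non-locally modular o-minimal relics of dimension $1$ were ruled out in \cite{HOP}, and those of dimension at least $3$ in \cite{CasOmin}. Two-dimensional expansions of groups were treated in \cite{EHP}. For algebraically closed fields, and for the real sorts of algebraically closed valued fields, the trichotomy is proved in \cite{CasACF} and \cite{CHY}.

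This paper concerns the \textit{$T$-convex fields} $\CR_V$ of \cite{vdDL}. Here $\CR$ is a model of an o-minimal theory $T$ of fields, and $V$ is a proper convex subring closed under the continuous $\emptyset$-definable functions $R\to R$. The main theorem of Castle and Hasson \cite[Theorem 1]{CH} says that a non-locally modular strongly minimal $\CR_V$-relic with universe $M\subset R^m$ has $\dim(M)=2$. It does not produce a field, and it does not apply to imaginary sorts. In \cite{CH} the imaginary sorts are handled for pure real closed valued fields, and a strategy is proposed for power bounded $T$. That strategy needs the value group and $R/V$ to be locally linear, which is noted there to be unknown for exponential $T$. We remove all of these restrictions.

\begin{convention}
Unless a structure is specified, \textit{definable} means definable with parameters in the ambient structure, imaginary sorts included. A convex subring of a field may be the whole field, in which case the residue field is the field itself.
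\end{convention}

\begin{introtheorem}\label{T: tconvex}
Let $\CR_V$ be any $T$-convex field, and let $\CM=(M,\dots)$ be any non-locally modular strongly minimal $\CR_V$-relic. Then there is a definable convex subring $O\subset R$, with residue field $K$, such that:
\begin{enumerate}
\item $\CM$ interprets a field $\FF$ which is definably isomorphic to $K(\sqrt{-1})$ and is in $\CM$-definable finite correspondence with $M$.
\item Every $\CM$-definable subset of a power of $\FF$ is constructible.
\item $M$ embeds definably into $K^3$.
\end{enumerate}
If $M\subset R^m$ then $O=R$. If $T$ is power bounded then $O$ is $R$ or $V$.
\end{introtheorem}

For $M\subset R^m$, item (1) gives $\dim(M)=2$, so the theorem of Castle and Hasson follows. Conversely, for every definable convex subring the pure field $K(\sqrt{-1})$ is a non-locally modular strongly minimal relic. If $T$ is exponential there are such rings besides $R$ and $V$, for example the convex hull of $\pm\exp(aV)$ for $a>V$.

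The proof makes no use of $T$-convexity. A subset of $R^m$ is \textit{externally definable} if it is the trace on $R^m$ of a set definable in an elementary extension of $\CR$. An \textit{external expansion} of $\CR$ is an expansion by any collection of such sets. Examples are the expansions by arbitrarily many convex sets, and the Shelah expansion.

\begin{introtheorem}\label{T: main}
Let $\CN$ be an external expansion of a dense o-minimal structure $\CR$, and let $\CM$ be a non-locally modular strongly minimal $\CN$-relic. Then there are an $\CR$-definable real closed field on an interval of $R$, and an $\CN$-definable convex subring $O$ of it, whose residue field $K$ satisfies (1)--(3) of Theorem \ref{T: tconvex}. If $\CR$ expands an ordered field, that field may be used.
\end{introtheorem}

The case $\CN=\CR$ is Peterzil's conjecture. We do not assume it; the proof covers it along with the other cases.

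Sections 2--5 locate the residue field. Following \cite{HHP,HHPgps}, we find inside $M$ a quotient of an interval by a convex equivalence relation. We have no classification of such quotients, so we extract a good coordinate from the relic itself. Its plane curves give a family of foliations, and an argument with the Blaschke curvature of a web (Lemma \ref{L: web}) shows that the slope of these foliations is a coordinate in which the classes are small. The classes then turn out to be cosets of the maximal ideal of a convex subring.

Sections 6--8 interpret the field. The outline is that of \cite{CasACF}, \cite{CHY} and \cite[\S 11]{CH}: the relic detects certain limit points, hence detects tangency, hence has codes for slopes, and the codes form a field configuration. In those papers the slopes are scalars. Here they are matrices, and a tangency need not visibly be a limit of double intersections. We get around this in Proposition \ref{P: codes} by computing the limit of the condition that two curves meet at two nearby points, and showing that this limit forces the slopes to agree. Section 9 deduces the two theorems. Other borrowed ideas are credited where they are used. We assume familiarity with o-minimality \cite{vdD} and with basic geometric stability theory \cite{Pil}.

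\section{Convex Quotients}

\textbf{Until Section 9, $\CN$ is a sufficiently saturated and homogeneous elementary extension of an external expansion of a dense o-minimal structure, and $\CR$ is its o-minimal reduct.} Parameter sets are small.

\begin{fact}\label{F: basic}\hfill
\begin{enumerate}
\item The theory of $\CN$ is weakly o-minimal. In particular it is dp-minimal, and every definable set has finite dp-rank.
\item If $Z\subset R^m$ is definable and $S\subset Z$ is small, there is an $\CR$-definable $Z_0$ with $S\subset Z_0\subset Z$.
\item In $\CN^{eq}$ we have $\acl=\dcl$. So definable finite-to-one maps are piecewise injective, and definable families of non-empty finite sets have definable choice functions.
\end{enumerate}
\end{fact}

Indeed, in an external expansion every definable subset of $R^m$ is externally definable \cite{BP,She}, which gives (1). By the existence of honest definitions \cite[\S 1.1]{CS}, for each such set $Z$ there is a formula $\psi(x,z)$ of $\CR$ such that every finite subset of $Z$ lies in some $\psi(R,d)\subset Z$. This is a first order scheme, so it passes to $\CN$, and saturation gives (2). Item (3) holds in all weakly o-minimal theories \cite[Lemma 2.16]{Mel}.

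\begin{definition}
A \textit{convex quotient} is an infinite ordered set $D=I/E$, where $I\subset R$ is definable and convex, $E$ is a definable equivalence relation with convex classes, and either $E$ is equality or no class has a largest element. We write $[x]$ for the class of $x$.

An interval of $I$ is \textit{long} if it meets infinitely many classes. A \textit{box} in $I^m$ is a product of long closed intervals, and a point of the box is \textit{interior} if each coordinate cuts its side into two long intervals. A \textit{grid} is a product of $m$ countably infinite sets, each consisting of pairwise inequivalent points. We use the same words for the images of these objects in $D^m$.
\end{definition}

Definable subsets of $D$ are finite unions of convex sets, and an infinite interval of $D$ is again a convex quotient. The next lemma is essentially in \cite[Lemma 7.3]{HHPgps}.

\begin{lemma}\label{L: quotient}
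Every infinite definable set $Y$ contains a definable copy of a convex quotient.
\end{lemma}
\begin{proof}
Take a definable partial map $\pi:R^m\to Y$ with infinite image and $m$ minimal. If $m>1$ then each $\pi(a,\cdot)$, for $a\in R^{m-1}$, has finite image. By Fact \ref{F: basic}(3) the image of $\pi$ is then covered by the images of finitely many maps on $R^{m-1}$, a contradiction. So $m=1$. The union of the first convex components of the fibers of $\pi$ has a convex component $I$ with infinite image. Let $E$ be the kernel of $\pi$ on $I$. The set of largest elements of classes is finite or contains an interval, so after shrinking $I$ we obtain a convex quotient.
\end{proof}

\begin{lemma}\label{L: boxes}
Let $D=I/E$ be a convex quotient.
\begin{enumerate}
\item A definable subset of $I^m$ which contains a grid contains a box.
\item If a box is partitioned into finitely many definable sets, one of them contains a box.
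\item The intersection of a countable decreasing chain of boxes contains a box.
\item The image of a box of $D^m$ under a definable finite-to-one map to $D^m$ contains a box.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), Ramsey's theorem and compactness give increasing sequences $S_1,\dots,S_m$ of inequivalent points, indexed by $\mathbb Q$ and mutually indiscernible over the parameters, whose product lies in the given set $Y$ (respectively, in one piece $Y$). For $b\in S_2\times\dots\times S_m$, the fiber $Y_b$ is a finite union of convex sets containing $S_1$. So it contains $[s,s']$ for some, and hence all, $s<s'$ in $S_1$. Fix $s<s'$. The set of $b$ with $[s,s']\subset Y_b$ contains a grid, and we conclude by induction on $m$.

Item (3) is saturation. By \cite[Theorem 0.3]{Sim}, in a linearly ordered dp-minimal structure a definable set of $m$-tuples has dp-rank $m$ if and only if it contains a product of infinite definable sets. Applied to $D$ this gives (4), since finite-to-one maps preserve dp-rank.
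\end{proof}

We use Lemma \ref{L: boxes} constantly, often just saying that we shrink a box.

\begin{definition}
A definable function $F$ from a box of $D^m$ to $D$ is \textit{regular} if it is induced by a continuous $\CR$-definable function $f$ on a box of $I^m$, called a \textit{lift}, and each of $F$ and $f$ is, in each variable, everywhere constant, everywhere strictly increasing or everywhere strictly decreasing.
\end{definition}

By the intermediate value theorem for $f$, a regular function maps intervals onto intervals in each variable.

\begin{lemma}\label{L: regular}
Every definable function $F$ from a box of $D^m$ to $D$ is regular on a smaller box.
\end{lemma}
\begin{proof}
Unless $F$ is constant on a box, we may assume that no value of $F$ is the least element of $D$. Let $Z=\{(x,y):[y]=F([x])\}$. Choose a point of $Z$ above each point of a grid, and take an $\CR$-definable $Z_0\subset Z$ containing these points. Its projection contains a box. On this box put $f(x)=\inf\{y:(x,y)\in Z_0\}$. As $E$ is equality or no class has a largest element, $f$ induces $F$. Off a set with empty interior, $f$ is continuous and is locally constant or locally strictly monotone in each variable. So $f$ is as required on a smaller box, and $F$ is weakly monotone there.

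Consider the set of points at which the first coordinate can be increased in $D$ without changing $F$. If its complement contains a box, then $F$ is strictly monotone in the first variable on that box. Otherwise the set itself contains a box. Fix an interior value $x_1$ of the first coordinate, and a grid in the other coordinates. For each $b$ in this grid, $F(\cdot,b)$ is constant on a long interval starting at $x_1$. One long interval serves for the whole grid, and therefore for a box of $b$'s. Now repeat with the other variables.
\end{proof}

If $\CR$ expands a field, then after further shrinking $f$ is $C^r$ for any given $r$, and any finitely many $\CR$-definable functions have constant sign (positive, negative or zero).

\section{Plane Curves and Foliations}

\textbf{Until Section 9, $\CM$ is a non-locally modular strongly minimal $\CN$-relic.} We write $\rk$ and $\aclM$ for rank and algebraic closure in $\CM^{eq}$. Strong types and canonical bases are always taken in $\CM$. We name constants freely, always ensuring that the $\emptyset$-definable sets of $\CM$ are $\emptyset$-definable in $\CN$. We assume $\aclM(\emptyset)\cap M$ is infinite, so each element of $\CM^{eq}$ is interalgebraic with a tuple from $M$.

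\subsection{Plane Curves} This subsection takes place inside $\CM$. Call $(P,c)$ a \textit{curve} if $P\in M^2$, $\rk(P/c)=1$, and $c$ is interalgebraic with $\Cb(\stp(P/c))$. A \textit{point of $c$} is then a realization of $\tp_{\CM}(P/c)$. If $\rk(c)\geq2$, the two coordinates of $P$ are interalgebraic over $c$.

\begin{lemma}\label{L: curves}
Let $(P,c)$ be a curve, and suppose $c\notin\aclM(A)$.
\begin{enumerate}
\item If $P\notin\aclM(Ac)$ then $\rk(P/A)=2$.
\item If $P\notin\aclM(A)$ then $\rk(c/AP)<\rk(c/A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) failed we would have $\rk(P/A)=\rk(P/Ac)=1$, so the canonical base would lie in $\aclM(A)$. Under the hypothesis of (2) it follows that $\rk(P/Ac)<\rk(P/A)$, and we apply symmetry.
\end{proof}

Let $\rk(c)=k\geq 2$. By (1), any $k$ points of $c$ which are independent over $c$ form an $\CM$-generic tuple of $M^{2k}$, over which $c$ is algebraic. Take such points $(q_i,c_i)$, independent from $P$ over $c$, name the $q_i$, and replace $c$ by $(c_1,\dots,c_k)$. The curve is then \textit{normalized}, by which we mean that $c$ is $\CM$-generic in $M^k$ and
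\begin{quote}
if $j\leq k$ and $P_1,\dots,P_j$ are points of $c$, independent over $c$, then any $k-j$ coordinates of $c$ form a basis of $c$ over $P_1\dots P_j$.
\end{quote}

By non-local modularity, after naming constants there is a normalized curve with $k=2$ whose type is stationary. \textbf{Fix a $\emptyset$-definable set $L\subset M^2\times M^2$ of rank $3$ and degree $1$ in this type, such that every $(x,y,s_1,s_2)\in L$ satisfies $y\in\aclM(xs_1s_2)$ and $s_1\in\aclM(xys_2)$.} We will use:
\begin{equation}\label{E: two points}
\text{if }(P,s),(P',s)\in L,\ \rk(Ps)=3\text{ and }P'\notin\aclM(P),\text{ then }s\in\aclM(PP').
\end{equation}
If $P'\in\aclM(s)$ this holds because $\rk(s/P)=1$. Otherwise $P'$ is a point of $s$, and Lemma \ref{L: curves}(2) applies.

\subsection{A Family of Foliations} A \textit{$(j,j')$-slice} of a box is obtained by fixing all coordinates except the $j$th and the $j'$th. For a function $H(t,x)$ we write $H_x=H(\cdot,x)$. The maximality argument below adapts the use of critical sets in \cite{HHP} and \cite[\S 2]{CH}.

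\begin{proposition}\label{P: family}
Let $D\subset M$ be a convex quotient. There are $m\geq1$, a box $U\times W\subset D^{m+1}\times D$, and regular functions $H^1,\dots,H^m:U\times W\to D$ with the following property. For every $\CM$-generic pair $(x,x')\in W^2$, every box in $U$ contains a box $U'$ such that, for some $i$ and some $j\neq j'$, the map $(H^i_x,H^i_{x'})$ is injective on each $(j,j')$-slice of $U'$.
\end{proposition}
\begin{proof}
Let $m$ be maximal such that some box $X\subset D^m$ has a definable finite-to-one map to $M$. It exists because $M$ has finite dp-rank. Shrinking $X$, we regard it as a subset of $M$. An $\CM$-definable subset of $M^l$ of rank less than $l$ contains no product of infinite sets, so such sets can be avoided by shrinking boxes. Thus on a box $X\times Q\times W\subset D^m\times D\times D$ there is a definable $M$-valued function $G$ with $(x,G(u,q,x),u,q)\in L$, and we may assume it is injective in $u$. Put
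$$S(u,q,x)=\{q'\in Q: G(u,q,x)\in G(X,q',x)\}.$$
This is a finite union of convex sets. It contains $q$, and it depends only on $x$ and $G(u,q,x)$.

For $N\in\mathbb N$, consider the set of $(u,q,x)$ such that $q$ is among the last $N$ points of a convex component of $S(u,q,x)$. On this set each $G(\cdot,\cdot,x)$ is finite-to-one, so by maximality of $m$ it contains no box. By compactness some grid avoids all of these sets. Fix a value $q_0$ of $q$ from that grid. By saturation, one infinite interval to the right of $q_0$ lies in $S(u,q_0,x)$ for all $u,x$ from the grid. So for all $(u,q,x)$ in some box there is a unique $u'\in X$ with $G(u',q,x)=G(u,q_0,x)$. The map $(u,q,x)\mapsto(u',q,x)$ is injective, so its image contains a box $U\times W$. On this box set $H(u',q,x)=u$, and shrink so that the coordinates $H^i$ of $H$ are regular. Note that $H$ is injective in $u'$, and that each fiber of $H_x$ lies in a fiber of $G_x$.

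Now fix an $\CM$-generic pair $(x,x')$ and a box in $U$. By \eqref{E: two points} and compactness, $(G_x,G_{x'})$ is finite-to-one off an $\CM$-definable subset of $M^2$ of rank less than $2$. So we may assume that $(H_x,H_{x'})$ is finite-to-one. We change coordinates twice, using Lemma \ref{L: boxes}(4) to pass between boxes in the old and new coordinates.

First use $(H_x,q)$ as coordinates, and make the functions $H^i_{x'}$ regular in them. One of these, say $H^i_{x'}$, must be strictly monotone in $q$. So $(H_x,H^i_{x'})$ is injective on a box. It follows that the image of every smaller box under $(H^i_x,H^i_{x'})$ contains a box of $D^2$.

Return to the original coordinates $t=(t_1,\dots,t_{m+1})$. The function $H^i_x$ is not constant, so it is strictly monotone in some $t_j$. Replace the coordinate $t_j$ by $H^i_x$, and make $H^i_{x'}$ regular in these coordinates. By the previous paragraph it is not a function of $H^i_x$ alone. So it is strictly monotone in some $t_{j'}$ with $j'\neq j$, which is the required property.
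\end{proof}

\begin{remark}\label{R: binary}
The conclusion persists when $U\times W$ is shrunk. No single function to $D$ is injective on a slice, as a slice has dp-rank $2$. So if $(i,j,j')$ is given by the proposition, then $H^i$ is strictly monotone in $x$. After possibly exchanging $j$ and $j'$, it is also strictly monotone in $t_j$, and we always order $j,j'$ in this way. In particular there is a regular function of two variables which is strictly monotone in both.
\end{remark}

\begin{lemma}\label{L: dense}
$M$ contains a densely ordered convex quotient.
\end{lemma}
\begin{proof}
Otherwise, by Lemma \ref{L: quotient} and weak o-minimality, $M$ contains a discretely ordered one. Let $F(p,x)$ be a function as in Remark \ref{R: binary}, and orient both axes so that $F$ increases. Since $F$ maps intervals onto intervals, one step in either variable moves $F$ by exactly one step. Fix an interior point $(p_0,x_0)$, and define $\psi$ by $F(\psi(x),x_0)=F(p_0,x)$. The domain of $\psi$ is infinite and convex, and $F(\psi(x),x)$ moves two steps when $x$ moves one. The image of this function is infinite and has no two consecutive points. This contradicts weak o-minimality.
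\end{proof}

\textbf{From now on $D=I/E\subset M$ is densely ordered.} So an interval is long as soon as its endpoints are inequivalent, and regular functions are continuous in each variable.

Let $h^i$ be a lift of $H^i$, and suppose $H^i$ is strictly monotone in $t_j$. In a $(j,j')$-slice, each level set of $h^i_x$ is the graph of a continuous function of $t_{j'}$ on an interval. If the level set passes through an interior point, this interval is long, by continuity of $H^i$. Hence, for $x,x'$ and $(i,j,j')$ as in Proposition \ref{P: family},
\begin{equation}\label{E: levels}
h^i_{x'}\text{ is non-constant on some level set of }h^i_x\text{ in some }(j,j')\text{-slice}.
\end{equation}

\section{Reducing to Expansions of Fields}

This section can be skipped if $\CR$ expands a field. It plays the role of \cite[\S 3]{CH}. We use the trichotomy of Peterzil and Starchenko \cite[Theorem 1.1]{PS} in the following form. Suppose some continuous $\CR$-definable function near $(p,p)\in R^2$ is strictly monotone in both variables. Then there is an interval around $p$ which either carries an $\CR$-definable real closed field, or has the induced structure of an interval in an ordered vector space.

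\begin{proposition}\label{P: field}
Some long open interval of $I$ carries an $\CR$-definable real closed field, ordered by $<$.
\end{proposition}
\begin{proof}
Take the functions of Proposition \ref{P: family}, with lifts $h^i$ on a box $U\times W\subset I^{m+2}$. For each $\nu=(i,j,j')$ with $H^i$ strictly monotone in $t_j$, let $\Lambda_\nu(t,x)$ be the level set of $h^i_x$ through $t$ in its $(j,j')$-slice. Let $\Theta_\nu$ be the set of $(t,x)$ such that, for all $t'\in\Lambda_\nu(t,x)$ near $t$, the functions $h^i(t,\cdot)$ and $h^i(t',\cdot)$ have the same right germ at $x$. Shrink $U\times W$ so that it is contained in or disjoint from each $\Theta_\nu$. Then apply Proposition \ref{P: family} to an $\CM$-generic pair $x<x'$ to obtain one triple $\nu$.

Suppose $U\times W\subset\Theta_\nu$. Level sets are definably connected, so the germ is constant along each of them. Thus for $t,t'$ in one slice, the closed set $\{z:h^i(t,z)=h^i(t',z)\}$ contains a right neighborhood in $W$ of each of its points. If it contains $x$ it therefore contains $x'$, contradicting \eqref{E: levels}.

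So $U\times W$ is disjoint from $\Theta_\nu$, and by o-minimality each germ occurs only finitely often on a level set. Fix an interior point $(t,x)$ and put $p=h^i(t,x)$. Parametrize $\Lambda_\nu(t,x)$ as $t(q)$, where $q=t_{j'}$ ranges over a long interval, and put $k(q,z)=h^i(t(q),z)$. Thus $k(q,x)=p$. Choose pairwise inequivalent $q_1,q_2,\dots$ giving distinct germs. Let $I_0$ be any open interval around $p$. By saturation there is $z>x$ such that the values $k(q_l,z)$ are distinct and lie in $I_0$. By the monotonicity theorem, $k(\cdot,z)$ maps some long open interval $Q$ homeomorphically into $I_0$.

As $h^i$ is strictly monotone in $t_j$ and in $x$, it identifies neighborhoods of $t_j$ and of $x$ with neighborhoods of $p$. So the trichotomy applies at $p$. Let $I_0$ be the interval it provides. In the vector space case, identify $Q$ and a neighborhood of $x$ with subintervals of $I_0$ by the maps just described. Then $k$, where it takes values in $I_0$, becomes piecewise affine. The functions $k(q,\cdot)$ for $q\in Q$ all have value $p$ at $x$, so they have only finitely many right germs there, a contradiction. Hence $I_0$ carries a field. So does every open subinterval of it, and therefore so does $Q$.
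\end{proof}

Fact \ref{F: basic} applies equally to this interval, with the o-minimal structure induced by $\CR$. \textbf{From now on $R$ denotes this field (or the given field, if $\CR$ expands one), and we shrink $D$ so that $I\subset R$.}

\section{Finding a Residue Field}

\subsection{Thin Coordinates} We first exclude the possibility that $D$ looks like a value group in every coordinate.

\begin{definition}
Let $r$ be a continuous, strictly monotone, $\CR$-definable function on a long interval $W\subset I$. We call $r$ \textit{thick} on $W$ if there is $c\in R\setminus r(W)$ such that
$$1\leq\frac{r(x')-c}{r(x)-c}\leq2\quad\Longrightarrow\quad xEx'\qquad(x,x'\in W).$$
We call $r$ \textit{thin} on $W$ if it is thick on no long subinterval.
\end{definition}

The next lemma says, roughly, that one cannot turn a foliation of a web far in both directions without changing it in the quotient. The form $d\Gamma$ in the proof is the classical curvature of a $3$-web \cite{BB}. We write $\partial\log\lambda$ only as an abbreviation for $\partial\lambda/\lambda$.

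\begin{lemma}\label{L: web}
Let $u_0,u_1,u_2,w_0,w_2$ be $\CR$-definable $C^3$ functions from a box of $I^2$ to $I$, whose differentials are everywhere pairwise independent. Assume that:
\begin{enumerate}
\item $u_0,u_1,u_2$ induce functions on the corresponding box of $D^2$, any two of which together give an injective map to $D^2$;
\item $w_0$ and $w_2$ induce the same function as $u_1$.
\end{enumerate}
Choose non-vanishing $\CR$-definable $C^2$ functions $\lambda_l$ such that the forms $\omega_l=\lambda_l\,du_l$ satisfy $\omega_0+\omega_1+\omega_2=0$. For $l=0,2$ define $\theta_l$ by requiring $dw_l$ to be proportional to $\omega_1-\theta_l\omega_l$. Then $\theta_0$ and $\theta_2$ are not both everywhere greater than $1$.
\end{lemma}
\begin{proof}
Suppose they are. There is a unique $1$-form $\Gamma$ with $d\omega_l=\Gamma\wedge\omega_l$ for $l=0,1$, and the same equation then holds for $l=2$. For $l\in\{0,2\}$ use $(z,y)=(u_l,u_1)$ as local coordinates, and put $\rho_l=\lambda_l/\lambda_1$ and $\kappa_l=\partial_z\partial_y\log\rho_l$. Then $\Gamma=(\partial_z\log\lambda_1)\,dz+(\partial_y\log\lambda_l)\,dy$, so
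$$d\Gamma=\kappa_l\,dz\wedge dy=\frac{\kappa_l}{\lambda_l\lambda_1}\,\omega_l\wedge\omega_1.$$
Since $\omega_0\wedge\omega_1=-\omega_2\wedge\omega_1$, the functions $\kappa_0\rho_0$ and $\kappa_2\rho_2$ have opposite signs. So on a smaller box $\kappa_l\rho_l\geq0$ for one value of $l$. Fix this $l$ and drop it from the notation. Write $u=u_{2-l}$ for the third function.

The image of our box under $(z,y)$ meets every product of classes in some box, by (1) and Lemma \ref{L: boxes}(4). Its complement in that box therefore contains no box, so the image contains a box $Z\times Y$. Choose an $\CR$-definable section over $Z\times Y$, and shrink so that it is $C^3$. We may now regard everything as a function on $Z\times Y$. By (2) we have $w(z,y)\in[y]$. By (1), $u$ induces a function of $([z],[y])$ which is injective in $[z]$.

Fix an interior point $(z^*,y^*)$. By the intermediate value theorem, the level set of $w$ through this point is the graph $y=\eta(z)$ of a function $\eta:Z\to[y^*]$. Likewise, for each $y\in[y^*]$ there is a unique $\zeta(y)$ with $u(\zeta(y),y)=u(z^*,y^*)$, and $\zeta(y)\in[z^*]$. We have
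$$\eta'(z)=(\theta\rho)(z,\eta(z)),\qquad \zeta'(y)=-1/\rho(\zeta(y),y).$$
The map $g=\zeta\circ\eta\circ\zeta\circ\eta$ sends the closed interval $Z$ into its interior. So it has a least fixed point $z$, and $g'(z)\leq1$. Put $y=\eta(z)$, $\tilde z=\zeta(y)$ and $\tilde y=\eta(\tilde z)$. Then $\zeta(\tilde y)=z$, and
$$g'(z)=\theta(z,y)\,\theta(\tilde z,\tilde y)\cdot\frac{\rho(z,y)\,\rho(\tilde z,\tilde y)}{\rho(\tilde z,y)\,\rho(z,\tilde y)}.$$
As $\eta'$ has the sign of $\rho$, we have $\kappa\cdot(\tilde z-z)(\tilde y-y)\geq0$ throughout the box. Applying the mean value theorem once in each variable shows that the fraction is at least $1$. So $g'(z)>1$, a contradiction.
\end{proof}

\begin{proposition}\label{P: thin}
There is a thin function on some long interval of $I$.
\end{proposition}
\begin{proof}
Take the functions of Proposition \ref{P: family}, with $C^3$ lifts $h^i$ on $U\times W$. For $\nu=(i,j,j')$ put $r_\nu=\partial_{t_{j'}}h^i/\partial_{t_j}h^i$. Shrink so that each $\partial_{t_j}h^i$, and each $\partial_xr_\nu$ which is defined, has constant sign. Call $\nu$ \textit{active} if both signs are non-zero. By \eqref{E: levels}, every triple given by Proposition \ref{P: family} is active.

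Suppose there is no thin function. Fix a grid $S\subset U$. Pass successively to subintervals for the countably many pairs $(\nu,t)$ with $\nu$ active and $t\in S$. This gives a long interval $W^*$ on which all the functions $r_\nu(t,\cdot)$ are thick.

Let $x_0<x_1<x_2$ be inequivalent points of $W^*$. For $\{l,l'\}=\{0,2\}$ and $\xi$ between $x_1$ and $x_l$, put
$$\theta_l(\nu,t,\xi)=\frac{(r_l-r_{l'})(r-r_1)}{(r_1-r_{l'})(r_l-r)},\qquad\text{where }r_a=r_\nu(t,x_a),\quad r=r_\nu(t,\xi).$$
This increases as $\xi$ moves from $x_1$ toward $x_l$. Let $t\in S$, and let $c$ witness thickness of $r_\nu(t,\cdot)$. The ratios between $r_0-c$, $r_1-c$ and $r_2-c$ are infinite or infinitesimal relative to $\mathbb Q$. The two points $\xi$ at which $r-c$ equals $3(r_1-c)$ or $(r_1-c)/3$ lie in $[x_1]$, one on each side of $x_1$. At each of them the corresponding $\theta_l$ is infinitesimally close to $2$. By monotonicity and saturation, there are therefore $\xi_0,\xi_2\in[x_1]$ such that
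\begin{equation}\label{E: theta}
\theta_0(\nu,t,\xi_0)>1\quad\text{and}\quad\theta_2(\nu,t,\xi_2)>1
\end{equation}
for all active $\nu$ and all $t\in S$.

Choose a large finite set of points of $W^*$ whose classes are $\CM$-independent and $\CM$-generic. Choose $\xi_0,\xi_2$ for each increasing triple of them. The finitely many resulting conditions \eqref{E: theta} hold on $S$, so they hold on a box in $U$. Shrink this box by applying Proposition \ref{P: family} to each pair of our points in turn. By Ramsey's theorem there are $x_0<x_1<x_2$ all of whose pairs receive the same $\nu=(i,j,j')$.

On a $(j,j')$-slice put $u_a=h^i_{x_a}$ and $w_l=h^i_{\xi_l}$. These satisfy the hypotheses of Lemma \ref{L: web}, since $r_\nu$ is strictly monotone in $x$. We may take $\omega_a=(r_{a+1}-r_{a+2})(dt_j+r_a\,dt_{j'})$, with indices modulo $3$. The functions $\theta_l$ of that lemma are then $\theta_l(\nu,\cdot,\xi_l)$, so \eqref{E: theta} contradicts it.
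\end{proof}

\subsection{The Classes Are Cosets} We may take the thin function to be increasing. Shrink $D$, and transport $I$ and $E$ along this function. Then:
\begin{quote}
(T) For every long $W\subset I$ and every $c\in R\setminus W$, there is a long subinterval of $W$ on which $|x-c|$ varies by a factor of at most $2$.
\end{quote}
The following is a form of the Koebe principle from one-dimensional dynamics \cite{dMvS}.

\begin{lemma}\label{L: koebe}
Let $g:W\to I$ be a lift of a strictly monotone regular function of one variable. Then $|g'|$ varies by a factor of at most $4$ on some long subinterval.
\end{lemma}
\begin{proof}
Apply (T) to the two endpoints of a long interval in turn. This shows that the interval contains a long $[a,b]$ together with $[2a-b,2b-a]$. A positive concave function on the larger of these intervals varies by a factor of at most $2$ on the smaller one.

We may assume that $g$ is $C^3$, that $g'\neq0$, and that the Schwarzian derivative $Sg=g'''/g'-\frac32(g''/g')^2$ has constant sign. We have $(|g'|^{-1/2})''=-\frac12Sg\cdot|g'|^{-1/2}$. If $Sg\geq0$ then $|g'|^{-1/2}$ is concave and we are done. Otherwise $S(g^{-1})>0$, and we argue with $g^{-1}$ on $g(W)$.
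\end{proof}

\begin{proposition}\label{P: cosets}
There is a definable convex subgroup $J$ of $(R,+)$ such that all classes in some infinite interval of $D$ are cosets of $J$.
\end{proposition}
\begin{proof}
Let $f(x,y)$ be a $C^1$ lift of a function as in Remark \ref{R: binary}. Apply Lemma \ref{L: koebe} successively to $f(\cdot,y)$ for countably many inequivalent $y$. By Lemma \ref{L: boxes} we get long intervals $[a,b]$ and $Y$ such that, for each $y\in Y$, the function $|\partial_xf(\cdot,y)|$ varies by a factor of at most $4$ on $[a,b]$. Shrink $Y$ so that some point $c$ separates $f(a,Y)$ from $f(b,Y)$. By (T) we may shrink it further so that $|f(a,y)-c|$ and $|f(b,y)-c|$, and hence $|f(b,y)-f(a,y)|$, vary by a factor of at most $2$. The mean value theorem now gives $\lambda\neq0$ with $1\leq\partial_xf/\lambda\leq32$ on $[a,b]\times Y$.

Fix an interior point $x_0$ of $[a,b]$. Let $\Delta=\lambda\cdot([x_0]-x_0)$, let $J$ be the convex subgroup generated by $\Delta$, and let $Z=f(x_0,Y)$. For $z=f(x_0,y)\in Z$, the map $f(\cdot,y)$ sends $[x_0]$ onto $[z]$. Therefore
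$$z+\Delta\subset[z]\subset z+32\Delta\subset z+J.$$
Let $z$ be an interior point of $Z$, and let $h\in\Delta$. Then $z+h\in[z]$. Also $z-h\in Z$, since otherwise an endpoint $e$ of $Z$ would satisfy $z\in e+\Delta\subset[e]$. So $z\in[z-h]$. Thus $[z]$ is invariant under translation by $\pm\Delta$, and $[z]=z+J$. In particular $J$ is definable.
\end{proof}

\subsection{The Subgroup Is a Maximal Ideal}

\begin{theorem}\label{T: residue}
There is a definable convex subring $O\subset R$ such that an infinite interval of its residue field $K$ embeds definably into $M$. Moreover $M$ is internal to $K$.
\end{theorem}
\begin{proof}
By Proposition \ref{P: cosets} we may assume that $D$ is an interval in $R/J$. We claim that there is $\delta>J$ such that $\rho^2/\delta\notin J$ for all $\rho>J$.

Suppose not. Take the functions of Proposition \ref{P: family}, with $C^3$ lifts $h^i$ whose partial derivatives of order at most $3$ have constant sign. Let $O_J$ be the convex subring $\{c:cJ\subset J\}$. A first partial derivative of $h^i$ cannot lie outside $O_J$ on a whole box. Indeed, its absolute value attains a minimum there, and the mean value theorem would show that $h^i$ does not respect cosets of $J$. So after shrinking, all first partial derivatives are bounded by some $c\in O_J$.

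Choose $\delta>J$ less than a quarter of every side of the box. The second partial derivatives are monotone in each variable. So by the mean value theorem they are bounded by $2c/\delta$ at distance at least $\delta$ from the boundary. Take $\rho>J$ with $\rho^2/\delta\in J$; necessarily $\rho<\delta$. By Taylor's formula, each $h^i$ is affine modulo $J$ on the cube of radius $\rho$ about the center of the box. On this cube $H^i_x$ and $H^i_{x'}$ differ by a constant, so they have the same fibers. This contradicts Proposition \ref{P: family} and proves the claim.

Put $\mm=J/\delta$. This is a convex subgroup with $1\notin\mm$, and $\rho^2\in\mm$ implies $\rho\in\mm$. Hence $O=\{0\}\cup\{c\neq 0:1/c\notin\mm\}$ is a convex subring with maximal ideal $\mm$. After scaling and translating, $D$ contains an infinite interval of $K=O/\mm$.

Finally, by \cite[Corollary 2.12]{CH}, a non-locally modular strongly minimal relic of a saturated weakly o-minimal structure is internal to any definable set which has an infinite definable subset in finite correspondence with a subset of $M$.
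\end{proof}

\section{Calculus in the Residue Field}

The structure induced on $K$ need not be o-minimal, so we check that it has the differential calculus we need. Until Subsection \ref{SS: charts}, $K=O/\mm$ may be the residue field of any definable convex subring. It is a real closed field, which we give the order topology. It is also a convex quotient, so Section 2 applies to it.

\subsection{Smooth Functions}

\begin{definition}
A function $F$ from a neighborhood of $a\in K^m$ to $K^l$ is \textit{smooth at $a$} if, for every $r$, it is induced on some box around $a$ by an $\CR$-definable $C^r$ function whose partial derivatives of order at most $r$ take values in $O$.
\end{definition}

By saturation, a function which is smooth at $a$ is smooth on a neighborhood of $a$.

\begin{lemma}\label{L: calculus}\hfill
\begin{enumerate}
\item Smooth germs are differentiable, and are closed under ring operations, composition and partial derivatives. A smooth germ in one variable with zero derivative is constant.
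\item The inverse function theorem, and hence the implicit function theorem, holds for smooth germs.
\item If $F(z,\eps)$ is smooth at $(a,0)$ and $F(z,0)=0$ near $a$, then $F=\eps G$ with $G$ smooth at $(a,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use o-minimal calculus \cite[Chapter 7]{vdD} for the lifts. On a closed box the derivatives of a lift $f$ are bounded by a single element of $O$. So Taylor's formula for $f$ reduces modulo $\mm$ to Taylor's formula for $F$, and the derivatives of $F$ are the reductions of those of $f$. With the mean value theorem this gives (1).

For (2), suppose $DF(a)$ is invertible, and let $\tilde a$ lift $a$. Then $Df(\tilde a)\in GL_m(O)$. The bound on second derivatives gives $\|Df(\tilde a)^{-1}Df-1\|\leq\frac12$ on a ball about $\tilde a$ of radius outside $\mm$. So $f$ is injective on this ball, and its image contains a ball about $f(\tilde a)$ of radius outside $\mm$. By Cramer's rule the derivatives of $f^{-1}$ lie in $O$, so $f^{-1}$ induces a smooth inverse.

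For (3), subtract $f(z,0)$ from the lift. Taylor's formula gives $\partial_\eps^j(f/\eps)=\partial_\eps^{j+1}f(z,\xi)/(j+1)$ for some $\xi$ between $0$ and $\eps$, and the same applies to the $z$-derivatives of $f$. So $f/\eps$ extends to a $C^{r-1}$ function with derivatives in $O$.
\end{proof}

\begin{lemma}\label{L: sections}
If $Y\subset K^m\times K^l$ is definable and its projection contains a box of $K^m$, then $Y$ has a smooth section over a smaller box.
\end{lemma}
\begin{proof}
Apply Fact \ref{F: basic}(2) to the preimage of $Y$ in $O^{m+l}$ and to points above a grid. Definable choice gives an $\CR$-definable section $f$ of this preimage over a box. Given $r$, shrink so that $f$ is $C^{r+1}$ and its partial derivatives have constant sign. At an interior point, a monotone derivative lies between the difference quotients to the two endpoints. These lie in $O$ if the function takes values in $O$. So inductively the derivatives of order at most $r$ lie in $O$ on a smaller box. In particular $f$ respects cosets of $\mm$ there. Do this for every $r$, and use Lemma \ref{L: boxes}(3).
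\end{proof}

\begin{proposition}\label{P: generic}
Let $A\subset\CN^{eq}$, and let $a\in K^m$ satisfy $a_i\notin\acl(Aa_1\dots a_{i-1})$ for all $i$. Then all points of some neighborhood of $a$ realize $\tp(a/A)$. Every $A$-definable function to $K^l$ which is defined at $a$ is smooth at $a$.
\end{proposition}
\begin{proof}
By saturation, the first assertion says that $a$ is in the topological interior of each $A$-definable $Y\ni a$. Removing that interior from $Y$, it suffices to show that every such $Y$ contains a box. The fiber of $Y$ over $(a_1,\dots,a_{m-1})$ is infinite, so it contains a non-trivial closed interval. By induction the same holds over every point of a box. Lemma \ref{L: sections} lets us choose the endpoints continuously over a smaller box, so $Y$ contains a box.

By Lemma \ref{L: sections} again, an $A$-definable function is smooth at some realization of $\tp(a/A)$. Smoothness is invariant under automorphisms, so it is smooth at $a$.
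\end{proof}

The conclusion of the proposition does not depend on the order of the coordinates. So $\acl$ has the exchange property on $K$ over any parameter set, and we write $\dim(a/A)$ for the resulting dimension. As in \cite{Gag}, it extends additively to $\dcl(K)$: if $a\in\dcl(b)$ with $b\in K^m$, put $\dim(a/A)=\dim(b/A)-\dim(b/Aa)$. From now on the words \textit{generic} and \textit{independent}, without the prefix $\CM$, refer to $\dim$.

\begin{lemma}[Sard]\label{L: sard}
Let $F$ be $A$-definable. If $a\in K^m$ and $F(a)\in K^l$ are each generic over $A$, then $DF(a)$ is surjective.
\end{lemma}
\begin{proof}
Extend $F(a)$ by coordinates of $a$ to a generic $m$-tuple. This tuple is interdefinable with $a$ over $A$, so the extended map has a smooth local inverse.
\end{proof}

\subsection{Charts and Coherence}\label{SS: charts}

\textbf{Fix $K$ as in Theorem \ref{T: residue}, name parameters so that $M\subset\dcl(K)$, and put $n=\dim(M)>0$.} For tuples and parameters in $\CM^{eq}$ we have $\dim(a/A)\leq n\cdot\rk(a/A)$. Following \cite{CasACF}, call $a$ \textit{coherent} over $A$ if equality holds. Both sides are additive. So if $a$ is coherent over $A$ and $b,b'\in\aclM(Aa)$, then $b$ is coherent over $Ab'$. Among such tuples, independence and $\CM$-independence therefore agree.

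A \textit{chart} is a $\emptyset$-definable injection of a subset of $M$ into a finite disjoint union of copies of $K^n$. Every generic $a\in M$ lies in a chart, after naming parameters in $\CN$ which are independent from $a$ and from any given finite set $C\subset\dcl(K)$. Indeed, take $b\in K^m$ with $a\in\dcl(b)$ and $b$ independent from $C$ over $a$, and name a basis of $b$ over $a$. Then $a$ becomes interdefinable with an element of $K^n$.

A chart on $X$ can be extended by a chart on $X'$, using the second only on $X'\setminus X$. So we can keep adding generic elements to one chart, without changing any dimensions among the finitely many tuples already chosen. We identify elements with their coordinates in this chart. Neighborhoods and derivatives refer to these coordinates. The same applies to any strongly minimal set in $\CM^{eq}$.

\section{Detecting Tangency}

Let $x,y\in M$ lie in the chart, with $x$ generic over $C$ and $y\in\acl(Cx)$. Then $y=F(x)$ for a $C$-definable function $F$, whose germ at $x$ is unique and smooth. The \textit{slope} $\partial(x\to y/C)$ is the $n\times n$ matrix $DF(x)$. We begin with a version of \cite[Lemma 10.8]{CH}.

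\begin{lemma}\label{L: transverse}
Let $(x,y,s)$ be generic in $L$, with coordinates in the chart. Let $s'$ realize $\tp(s/xy)$ and be independent from $s$ over $xy$. Then $\partial(x\to y/s)-\partial(x\to y/s')$ is invertible.
\end{lemma}
\begin{proof}
Write $y=g(s,x)=g(s',x)$ with $g$ $\emptyset$-definable, and call the two slopes $\alpha$ and $\alpha'$. Lemma \ref{L: curves}(1) with $A=s'$ shows that $(x,y)\in\aclM(ss')$. So $(s,s')$ is generic in $M^4$, and $x=h(s,s')$ with $h$ smooth. The identity $g(s,h)=g(s',h)$ holds near $(s,s')$. Differentiating it in $s$ gives $\partial_sg+(\alpha-\alpha')\partial_sh=0$. By Lemma \ref{L: sard}, $\partial_sg$ is surjective. Hence so is $\alpha-\alpha'$.
\end{proof}

\subsection{Limit Points} The next lemma is the case we need of the detection of closures from \cite{CasACF} and \cite{CHY}, and the counting idea is theirs. We give a proof because $M$ is an imaginary sort.

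\begin{lemma}\label{L: limit}
Let $A\subset M$ be finite, $x\in A$, and $u=(u_1,\dots,u_r)\in M^r$. Suppose each $(x,u_i)$ is generic in $M^2$, with coordinates in the chart. Let $p$ be a complete $\CM$-type over $A$ whose realizations $(x',u')$ satisfy $\rk(x'u'/A)=r$ and $\rk(x'u'_i/A)=2$ for all $i$. If every neighborhood of $(x,u)$ contains a realization of $p$, then $\rk(u/A)<r$.
\end{lemma}
\begin{proof}
Suppose $\rk(u/A)=r$. Choose $Z\in p$ of rank $r$ such that every $(x',u')\in Z$ satisfies $\rk(u'/Ax'u'_i)\leq r-2$ for all $i$. For $s=(s_1,\dots,s_r)\in(M^2)^r$ put
$$Z_s=\{(x',u')\in Z:(x',u'_i,s_i)\in L\text{ for all }i\}.$$
Choose $s$ with $(x,u_i,s_i)\in L$ for all $i$ and $\dim(s/Au)=rn$. As $u\in\aclM(xs)$, we have $\rk(s/A)=2r$.

Let $\tilde z=(\tilde x,\tilde u)\in Z_s$. Since $\rk(s/A\tilde z)\leq r$, we get $\rk(\tilde z/A)=r$ and $\tilde z\in\aclM(As)$. So $Z_s$ is finite, say of size $N$, and $|Z_{s'}|=N$ for every $s'$ which is $\CM$-generic over $A$. By the choice of $Z$, each $(\tilde x,\tilde u_i)$ has rank $2$ over $A$. So it is not in $\aclM(xu_i)$, and $s_i\in\aclM(xu_i\tilde x\tilde u_i)$ by \eqref{E: two points}. Thus $\tilde z$ and $s$ are $\CM$-interalgebraic over $Au$, and $\dim(\tilde z/Au)=rn$. By coherence, $(\tilde x,\tilde u_i)$ is generic in $M^2$ over $Au$. So the interalgebraic tuples $(x,u_i,\tilde x,\tilde u_i)$ and $(x,\tilde x,s_i)$ are generic in $M^4$.

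Add the coordinates of $s$ and of all points of $Z_s$ to the chart. Write $u_i=\ell_i(x,s_i)$ and $\tilde u_i=\tilde\ell_i(\tilde x,s_i)$, where $\ell_i$ and $\tilde\ell_i$ are $\emptyset$-definable functions with graphs in $L$. They are smooth at these points, and by Lemma \ref{L: sard},
\begin{equation}\label{E: invertible}
(\partial_s\ell_i,\partial_s\tilde\ell_i):K^{2n}\to K^{2n}\text{ is invertible.}
\end{equation}

\textit{The points of $Z_s$ persist.} Let $b\in K^{rn}$ be a basis of $\tilde z$ over $Au$. Write $\tilde z=\psi(b)$ and $s=\sigma(b)$, with $\psi=(\psi_0,\dots,\psi_r)$ and $\sigma$ definable over $Au$. Near $b$, the map $\psi$ takes values in $Z$. Put
$$\Phi(b',s')=\big(\psi_i(b')-\tilde\ell_i(\psi_0(b'),s'_i)\big)_{i=1}^r.$$
For $b'$ near $b$ we have $\Phi(b',\sigma(b'))=0$ and $\ell_i(x,\sigma_i(b'))=u_i$. Differentiating gives $\partial_b\Phi=(\partial_s\tilde\ell_i\cdot D\sigma_i)_i$ and $\partial_s\ell_i\cdot D\sigma_i=0$. So by \eqref{E: invertible}, $\partial_b\Phi$ has the same kernel as $D\sigma$. This kernel is trivial, by Lemma \ref{L: sard} applied to a basis of $s$ over $Au$. By the implicit function theorem, $Z_{s'}$ meets any given neighborhood of $\tilde z$ once $s'$ is close enough to $s$.

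\textit{A new point appears.} Note that $(x,u)\notin Z_s$. Take disjoint neighborhoods of the $N+1$ points of $Z_s\cup\{(x,u)\}$. Let $z'=(x',u')$ realize $p$ and be sufficiently close to $(x,u)$. As each $\partial_s\ell_i$ is surjective, we can solve the equations $\ell_i(x',s'_i)=u'_i$ with $s'$ close to $s$ and $\dim(s'/Az')=rn$. Then $z'\in Z_{s'}$, so $|Z_{s'}|>N$. Hence $s'$ is not $\CM$-generic over $A$.

Since $\rk(z's'/A)=2r$, it follows that $z'\notin\aclM(As')$. Let $z''$ realize $\tp_{\CM}(z'/As')$, with $z''\notin\aclM(As'z')$. Its first coordinate is then outside $\aclM(As'z')$ too, so \eqref{E: two points} gives $s'\in\aclM(z'z'')$. Therefore $\rk(z''/Az')\geq\rk(s'/Az')+1=r+1$. This contradicts $z''\in Z$.
\end{proof}

\subsection{Codes for Slopes} We now show that a slope depends on only one element of $M$, however complicated the curve is. This is a weak form of the existence of codes in \cite{CHY} and \cite[\S 11]{CH}, and it needs no hypothesis relating tangency to multiple intersections. The elimination procedure in Step 1 is of the kind used in Ziglin's lemma \cite{Zig}.

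\begin{proposition}\label{P: codes}
Let $P=(x,y)$ be generic in $M^2$, with coordinates in the chart. Let $C$ be a tuple from $M$ such that $CP$ is coherent, $x$ is generic over $C$, and $y\in\aclM(Cx)$. Put $\alpha=\partial(x\to y/C)$. Then, after naming parameters which are independent from any prescribed finite subset of $\dcl(K)$, there is $e\in M\cap\aclM(CP)$ with $\alpha\in\acl(Pe)$.
\end{proposition}
\begin{proof}
Let $c$ be a tuple from $M$ interalgebraic with $\Cb(\stp(P/C))$, and let $k=\rk(c)$. Then $(P,c)$ is a coherent curve, $\rk(c/P)=k-1$, and $\alpha=\partial(x\to y/c)$. If $k\leq2$ we are done, so assume $k\geq3$. Normalize the curve using generic constants $q_i$, and add the coordinates of $c$ to the chart. Now $(c,x)$ is generic in $M^{k+1}$, and $y=g(c,x)$ for a $\emptyset$-definable $g$. Let $v\in K^n$ be generic over $cx$, and put $B=xv$.

\medskip
\noindent\textit{Step 1.} There is a $B$-definable map $\phi(c',\eps)$ to $K^{2n}$, smooth at $(c,0)$, such that $\phi(c,0)$ is generic over $B$ and the following holds for $d,d'$ near $c$ and $\eps$ near $0$. If $\phi(d,\eps)=\phi(d',\eps)$, then $g(d,x)=g(d',x)$ and
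\begin{equation}\label{E: phi}
\begin{cases}
g(d,x+\eps v)=g(d',x+\eps v)&\text{if }\eps\neq0,\\
\partial_xg(d,x)\,v=\partial_xg(d',x)\,v&\text{if }\eps=0.
\end{cases}
\end{equation}

Start with
$$\phi(c',\eps)=\Big(g(c',x),\ \frac{g(c',x+\eps v)-g(c',x)}{\eps}\Big).$$
By Lemma \ref{L: calculus}(3), this has all the required properties except perhaps genericity. Let $\Omega_\phi(\eps)$ be the wedge product of the $c'$-differentials of its $2n$ coordinates at $(c,\eps)$. We claim that $\Omega_\phi$ vanishes to finite order at $0$.

Let $\omega(x')$ be the wedge product of the $c'$-differentials of the $n$ coordinates of $g$ at $(c,x')$. Then $\eps^n\Omega_\phi(\eps)=\omega(x)\wedge\omega(x+\eps v)$. For small generic $\eps$, the points of $c$ above $x$ and $x+\eps v$ are independent over $c$, so together they are generic in $M^4$. Lemma \ref{L: sard} then gives $\omega(x)\wedge\omega(x+\eps v)\neq0$.

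The germs at $x$ of $cv$-definable $K$-valued functions form a field, by Proposition \ref{P: generic}. The directional derivative $\partial_v$ is a derivation of it. The span of the vectors $\partial_v^j\omega$ over this field is stable under $\partial_v$. So the vectors of its reduced echelon basis are killed by $\partial_v$, and are constant along $x+\eps v$. Hence for small $\eps$ the vector $\omega(x+\eps v)$ lies in the $K$-span of the $\partial_v^j\omega(x)$. It follows that $\omega(x)\wedge\partial_v^j\omega(x)\neq0$ for some $j$, which proves the claim.

Suppose $\phi(c,0)$ is not generic over $B$. Then $\phi_j(c,0)=F(\bar\phi(c,0))$ for some coordinate $\phi_j$, some tuple $\bar\phi$ of other coordinates with $\bar\phi(c,0)$ generic over $B$, and some $B$-definable $F$. The function $F$ is smooth at this point. As $c$ is generic over $B$, the identity holds for all $c'$ near $c$. So we may replace $\phi_j$ by the smooth function $(\phi_j-F(\bar\phi))/\eps$. The old $\phi$ is a function of the new one and $\eps$, so the stated implications persist. The replacement divides $\Omega_\phi$ by $\eps$, so it can be made only finitely often. This completes Step 1.

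\medskip
Put $\sigma=\phi(c,0)$. Choose realizations $c^0=c,c^1,c^2$ of $\tp(c/B\sigma)$ which are independent over $B\sigma$ and close enough to $c$ for Step 1 to apply. This is possible by Proposition \ref{P: generic}, applied to a basis of $c$ over $B\sigma$. Note that $P$ is a point of each $c^i$.

\medskip
\noindent\textit{Step 2.} If $d,d'$ are two of $c^0,c^1,c^2$, then $\rk(d'/Pd)=k-2$ and $\partial_xg(d,x)=\partial_xg(d',x)$.

Put $A=Pd$, and note that $\dim(d'/Av)=(k-2)n$. Let $N_0$ be a small model containing all the data. Call a point \textit{infinitesimally close} to a point of $N_0$ if it lies in every $N_0$-definable neighborhood of that point. By Lemma \ref{L: sard}, $\phi(\cdot,0)$ is a submersion at $d'$. So we can choose $\eps\neq0$ infinitesimally close to $0$, and $d^*$ infinitesimally close to $d'$, with
$$\phi(d^*,\eps)=\phi(d,\eps),\qquad\dim(d^*/N_0\eps)=(k-2)n.$$
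Put $x^*=x+\eps v$ and $P^*=(x^*,g(d,x^*))$. By Step 1 and Proposition \ref{P: generic}, both $P$ and $P^*$ are points of both $d$ and $d^*$.

Since $x^*\notin N_0$, Lemma \ref{L: curves}(1) for the curve $(P^*,d)$ gives $\rk(P^*/P)=2$. Lemma \ref{L: curves}(2) for $(P^*,d^*)$ then gives
$$k-2\geq\rk(d^*/PP^*)\geq\rk(d^*/Ax^*)\geq k-2.$$
So equality holds, and $\rk(P^*/Pd^*)=2+(k-2)-(k-1)=1$. Thus $P$ and $P^*$ are $\CM$-independent over $d^*$. As the curve is normalized, any $k-2$ coordinates of $d^*$ form a basis over $PP^*$, and hence over $Ax^*$. Since $k\geq3$, we obtain
$$\rk(x^*d^*_1\dots d^*_{k-1}/A)=k-1,\qquad\rk(x^*d^*_i/A)=2.$$

Let $p=\tp_{\CM}(x^*,d^*_1,\dots,d^*_{k-1}/A)$ and $u=(d'_1,\dots,d'_{k-1})$. Each set in $p$ meets every $N_0$-definable neighborhood of $(x,u)$, and hence every neighborhood. By saturation, every neighborhood contains a realization of $p$. Lemma \ref{L: limit} gives $\rk(u/A)\leq k-2$. As $d'\in\aclM(Pu)$, we get $\rk(d'/A)\leq k-2$.

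It follows that $\dim(d'/A)=\dim(d'/Av)=(k-2)n$ and $\rk(d'/A)=k-2$. Since $v$ is generic over $A$, it is therefore generic over $Ad'$. By \eqref{E: phi}, $v$ lies in the kernel of $\partial_xg(d,x)-\partial_xg(d',x)$. This matrix is definable over $Ad'$, so it is zero.

\medskip
\noindent\textit{Step 3.} We have $\dim(c^2/Pc^0c^1)\geq(k-2)n$. So by Step 2, $c^2$ has rank $k-2$ over each of $Pc^0$, $Pc^1$ and $Pc^0c^1$. Hence $e=\Cb(\stp(c^2/Pc^0c^1))$ lies in $\aclM(Pc^0)\cap\aclM(Pc^1)$. It is not in $\aclM(P)$, because $\rk(c^2/P)=k-1$. Therefore
$$k-2\geq\rk(c^0/Pe)\geq\rk(c^0/Pc^1)=k-2.$$
So $\rk(e/P)=1$, and $c^0,c^1$ are $\CM$-independent over $Pe$. The tuple $Pc^0c^1$ is coherent, so they are independent over $Pe$. By Step 2, $\alpha\in\dcl(Pc^0)\cap\dcl(Pc^1)$, and thus $\alpha\in\acl(Pe)$. Finally, replace $e$ by an element of $M$ which is $\CM$-interalgebraic with it over $P$.
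\end{proof}

\section{Interpreting a Field}

\subsection{Building a Field Configuration}

\begin{fact}[Hrushovski; see \cite{Bou}, \cite{Pil}, \cite{HS}]\label{F: configuration}
Let $g_1,g_2,g_3,u_1,u_2,u_3$ be tuples in a strongly minimal structure. Call $\{g_1,g_2,g_3\}$, $\{g_1,u_1,u_2\}$, $\{g_2,u_2,u_3\}$ and $\{g_3,u_1,u_3\}$ the lines. Suppose that, over some parameter set:
\begin{enumerate}
\item each $g_j$ has rank $2$, each $u_j$ has rank $1$, and every triple other than a line is independent;
\item each $g_j$ is algebraic over the other two;
\item on each line $\{g_l,u_i,u_j\}$, the tuples $u_i$ and $u_j$ are interalgebraic over $g_l$;
\item on each such line, $g_l$ is interalgebraic with $\Cb(\stp(u_iu_j/g_l))$.
\end{enumerate}
Then the structure interprets a strongly minimal algebraically closed field.
\end{fact}

To add slopes we use the chain rule for a function of two variables, as in \cite{CasACF} and \cite[\S 11]{CH}.

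\begin{theorem}\label{T: field}
$\CM$ interprets a strongly minimal algebraically closed field.
\end{theorem}
\begin{proof}
Name one coordinate of a generic point of $L$. The other three coordinates then have rank $2$ and are pairwise $\CM$-independent. Take independent generics $x,y_1,p_1,w_1,p_2,w_2$ of $M$. For $j=1,2$ choose $y_{j+1}$ so that $(p_j,w_j,y_{j+1})$ has the $\CM$-type of that triple. Let $\Pi$ consist of these eight elements.

Choose $u_1,a_1,b_1,a_2,b_2\in M^2$, of total dimension $5n$ over $\Pi$, with
$$(x,y_1,u_1),\ (y_j,p_j,a_j),\ (x,w_j,b_j)\in L\qquad(j=1,2).$$
Put $g_j=(a_j,b_j)$. The tuple $\Pi u_1g_1g_2$ is coherent of rank $11$, and is algebraic over $xu_1g_1g_2$. Similarly $\Pi g_1g_2$ has rank $10$, and is algebraic over $xy_1g_1g_2$. So $xu_1g_1g_2\in M^{11}$ and $xy_1g_1g_2\in M^{10}$ are generic.

Add all coordinates to the chart, and write $y_{j+1}=\gamma_j(p_j,w_j)$ with $\gamma_j$ $\emptyset$-definable. Define
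$$\mu_1=\partial(x\to y_1/u_1),\quad\alpha_j=\partial_p\gamma_j\cdot\partial(y_j\to p_j/a_j),\quad\beta_j=\partial_w\gamma_j\cdot\partial(x\to w_j/b_j).$$
All the factors are invertible, by Lemma \ref{L: sard}. By the chain rule,
\begin{align*}
\mu_2&:=\alpha_1\mu_1+\beta_1=\partial(x\to y_2/u_1g_1), &\alpha_3&:=\alpha_2\alpha_1=\partial(y_1\to y_3/xg_1g_2),\\
\mu_3&:=\alpha_2\mu_2+\beta_2=\partial(x\to y_3/u_1g_1g_2), &\beta_3&:=\alpha_2\beta_1+\beta_2=\partial(x\to y_3/y_1g_1g_2).
\end{align*}
Note that $\mu_3=\alpha_3\mu_1+\beta_3$. Apply Proposition \ref{P: codes} to these four slopes, obtaining elements $u_2,u_3,a_3,b_3$ for $\mu_2,\mu_3,\alpha_3,\beta_3$ respectively. Put $g_3=(a_3,b_3)$. We now work over $\Pi$. Call $u_j,a_j,b_j$ the \textit{codes} of $\mu_j,\alpha_j,\beta_j$. Each code has rank at most $1$, each matrix is algebraic over its code, and the codes together form a coherent tuple.

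None of the nine matrices is algebraic. For the original five this follows from Lemma \ref{L: transverse}, since $\acl=\dcl$. If $\mu_2$ or $\mu_3$ were algebraic, then $\mu_1$ would be algebraic over $g_1g_2$, which is independent from $u_1$. The equations $\alpha_1=\alpha_2^{-1}\alpha_3$ and $\beta_2=\beta_3-\alpha_2\beta_1$ deal with $\alpha_3$ and $\beta_3$ in the same way. So each code has rank exactly $1$, and:
\begin{quote}
$(*)$ If one of the matrices is algebraic over some others, then its code is $\CM$-algebraic over their codes.
\end{quote}
Indeed, otherwise its code would be independent from theirs, by coherence, and the matrix would be algebraic.

Conditions (2) and (3) of Fact \ref{F: configuration} follow from $(*)$. The whole configuration has rank $5$, and $\rk(g_1g_2)=4$, so $\rk(g_3)=2$. A triple $\{g_i,g_j,u_l\}$ has the whole configuration in its $\CM$-algebraic closure. By $(*)$, the same is true of a triple $\{g_l,u_i,u_j\}$ other than a line once we add $a_2$ (if $l=1$) or $a_1$ (if $l=2,3$). It is also true of $\{u_1,u_2,u_3\}$ once we add $a_1$ and $a_2$. Counting ranks gives (1).

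For (4), apply an automorphism of $\CN$ over $\Pi g_1g_2$ which moves $u_1$ to an independent conjugate. Denote images by primes. The automorphism fixes $\acl(\Pi g_1g_2)$ pointwise. The codes and their images together are coherent, so $(*)$ still applies. By Lemma \ref{L: transverse}, $\mu_1-\mu_1'$ is invertible, and hence so is each $\mu_i-\mu_i'$. On a line $\{g_l,u_i,u_j\}$ with $i<j$ we have
$$\alpha_l=(\mu_j-\mu_j')(\mu_i-\mu_i')^{-1},\qquad\beta_l=\mu_j-\alpha_l\mu_i.$$
So $g_l\in\aclM(u_iu_ju_i'u_j')$. If $e=\Cb(\stp(u_iu_j/g_l))$, it follows that $g_l\in\aclM(eu_iu_i')$. But $u_iu_i'$ is $\CM$-independent from $g_l$, and $e\in\aclM(g_l)$. Hence $g_l\in\aclM(e)$.
\end{proof}

\subsection{Identifying the Field} We use the familiar representation of a field by Jacobian matrices, as in \cite[Theorem 4.21]{HHP} (see also \cite[\S 6]{AHHJP}), together with the method of Ma\v r\'ikov\'a \cite{Mar} for obtaining smoothness at special points.

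\begin{proposition}\label{P: identify}
The field $\FF$ of Theorem \ref{T: field} is definably isomorphic to $K(\sqrt{-1})$.
\end{proposition}
\begin{proof}
Name the parameters of $\FF$, and fix a generic $e\in\FF$ and a chart containing it. For $\lambda\in\FF$ put $m_\lambda(z)=e+\lambda(z-e)$, and put $\sigma(z,z')=z+z'-e$. Let $p,p'$ be independent generics of $\FF$ over $e\lambda$. If $\lambda\neq0$, then $m_\lambda$ is the composition of translation by $p$, multiplication by $\lambda$, and translation by $e-\lambda(e+p)$. Starting from $e$, each of these maps is applied at a point which is generic over its parameter. Adding the intermediate points to the chart, we see that $m_\lambda$ is smooth at $e$. The formula $\sigma(z,z')=((z+p)+(z'+p'))-(p+p'+e)$ shows in the same way that $\sigma$ is smooth at $(e,e)$. Both of its partial derivatives there are the identity.

Since $m_{\lambda\lambda'}=m_\lambda\circ m_{\lambda'}$ and $m_{\lambda+\lambda'}=\sigma(m_\lambda,m_{\lambda'})$, the map $\lambda\mapsto Dm_\lambda(e)$ is a definable ring embedding of $\FF$ into a matrix ring over $K$. The $K$-span of its image is a finite-dimensional commutative $K$-algebra. Passing to the quotient by a maximal ideal embeds $\FF$ definably into $K(\sqrt{-1})$. If $l$ elements of $K(\sqrt{-1})$ are linearly independent over $\FF$, then $\FF^l$ embeds definably into $K^2$, so $l\leq2$. The extension is therefore finite. As $\FF$ is algebraically closed, it is trivial.
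\end{proof}

\subsection{Purity} The last step is a B\'ezout count, modeled on the proof of purity for Zariski geometries \cite{HZ}. Here $K$ may again be the residue field of any definable convex subring.

\begin{proposition}\label{P: pure}
Let $\CF$ be a strongly minimal $\CN$-relic which expands the field $\FF=K(\sqrt{-1})$. Then every $\CF$-definable set is constructible.
\end{proposition}
\begin{proof}
Let $C\subset\FF^2$ be a strongly minimal $\CF$-definable set, and name its parameters. A generic polynomial $\ell$ of degree $1$ has finitely many zeros on $C$, say $h_1(\ell),\dots,h_d(\ell)$. The functions $h_j$ are smooth at $\ell$, and they list the zeros of all nearby $\ell'$. A zero $P=h_j(\ell)$ has dimension $2$, since $\dim(\ell)=6$, $\dim(\ell/P)\leq4$ and $\dim(C)=2$. Expressing $P$ as a function of two of its $K$-coordinates gives a smooth surface $\Sigma\subset K^4$ through $P$, in which $h_j$ takes values near $\ell$. Differentiating $\ell'(h_j(\ell'))=0$ in the constant term of $\ell'$ shows that $\ell|_\Sigma$ has invertible differential at $P$.

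We claim that an $\CF$-generic polynomial of degree $m$ has at most $md$ zeros on $C$. Let $\ell_1,\dots,\ell_m$ be independent generic polynomials of degree $1$, lying in a small model $N_0$. Let $Q$ be generic and infinitesimally close to $\ell_1\cdots\ell_m$ over $N_0$. Suppose $Q$ vanishes at $P'=(a,b)\in C$. Then $|\ell_i(P')|/\max(1,|a|,|b|)$ is infinitesimal for some $i$. Changing one coefficient, we find $\ell'$ infinitesimally close to $\ell_i$ with $\ell'(P')=0$. So $P'$ is infinitesimally close to one of the $d$ zeros $P$ of $\ell_i$ on $C$, and lies on the corresponding surface $\Sigma$. The other factors do not vanish at $P$. So by the implicit function theorem, $Q$ has only one zero on $\Sigma$ infinitesimally close to $P$. This proves the claim.

Let $\Gamma$ be the smallest Zariski closed set containing a cofinite subset of $C$. It is irreducible. In the space of polynomials of degree at most $m$, let $I_m$ be the subspace of those vanishing on $\Gamma$, and let $\chi(m)$ be its codimension. Take $\chi(m)-1$ points of $C$ which are $\CF$-independent and $\CF$-generic. The polynomials vanishing at them form a space of dimension at least $\dim_{\FF} I_m+1$. Let $Q$ be $\CF$-generic in this space. Then $Q\notin I_m$, so the points are algebraic over $Q$. Hence $Q$ has rank at least $\chi(m)+\dim_{\FF} I_m$, so it is $\CF$-generic among all polynomials of degree at most $m$. The claim gives $\chi(m)-1\leq md$ for all $m$.

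So $\Gamma$ is a curve of degree at most $d$, and $C$ contains all points of $\Gamma$ on a generic line. The same would hold for a strongly minimal subset of $\Gamma\setminus C$, so this difference is finite. Thus, up to finite sets, the strongly minimal subsets of $\FF^2$ are exactly the irreducible algebraic curves.

Fix a small model $\FF_0$ of $\CF$. By induction on $l$, $\acl_{\CF}(\FF_0a_1\dots a_l)$ is the algebraic closure of the field $\FF_0(a_1,\dots,a_l)$. Indeed, put $\FF_1=\acl_{\CF}(\FF_0a_1\dots a_{l-1})$, and suppose $a_l\notin\FF_1$ and $b\in\acl_{\CF}(\FF_1a_l)$. Then $(a_l,b)$ is $\CF$-generic in a strongly minimal set over $\FF_1$, and the associated curve $\Gamma$ is defined over $\FF_1$.

Finally, let $a,a'$ be generic points over $\FF_0$ of one irreducible hypersurface defined over $\FF_0$. We claim that they have the same $\CF$-type over $\FF_0$. We may assume they are independent and the hypersurface has positive dimension. Then they are generic points of one generic plane section. That section is irreducible by Bertini's theorem, so it is strongly minimal, and the claim follows. Every irreducible variety is birational to a hypersurface. So $\CF$-types over $\FF_0$ are determined by field types, and compactness finishes the proof.
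\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{T: main}]
Pass to a sufficiently saturated and homogeneous elementary extension. Proposition \ref{P: field} and Theorem \ref{T: residue} provide the real closed field and the ring $O$. Theorem \ref{T: field} and Proposition \ref{P: identify} provide $\FF$. Being strongly minimal and interpretable in $\CM$, it is in $\CM$-definable finite correspondence with $M$. This gives (1). By Fact \ref{F: basic}(3), the correspondence yields a definable injection of $M$ into $\FF\times\{1,\dots,N\}\subset K^3$ for some $N$. This gives (3).

For the formulas just obtained, the existence of parameters for which (1) and (3) hold is a first order statement. So such parameters exist in the original structure. The resulting field has Morley rank $1$ in $\CM$, so it is strongly minimal. Apply Proposition \ref{P: pure}, in the saturated extension, to the structure which $\CM$ induces on it. A set which is constructible in the extension is constructible in the original structure, so (2) follows.
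\end{proof}

\begin{proof}[Proof of Theorem \ref{T: tconvex}]
Convex sets are externally definable, so Theorem \ref{T: main} gives (1)--(3). Suppose $M\subset R^m$. By (1) and Fact \ref{F: basic}(3) there is a definable finite-to-one map $K\to R^m$. If $O\neq R$, composing it with the residue map gives a definable map $O\to R^m$ with infinite image and infinite fibers. This is impossible, because algebraic closure in $\CR_V$ has the exchange property \cite[\S 5]{CH}.

If $T$ is power bounded, the residue field and the value group of $V$ are o-minimal with their induced structure \cite[Theorems A and B]{vdDII}. If $O\supset V$, the values of the units of $O$ form a definable convex subgroup of the value group, so $O$ is $V$ or $R$. If $O\subset V$, the image of $O$ is a definable convex subring of the residue field of $V$, so $O=V$.
\end{proof}

\end{document}
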